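\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corl}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\cO{\mathcal{O}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}

\title{A reconstruction theorem for spectral truncations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Riemannian spin manifolds can be recognized, and rebuilt, from finite matrices. The data are a Hermitian matrix $D$ and Hermitian matrices $X_1,\dots,X_m$ spanning an operator system. They are subject to four conditions, called order one, regularity, dimension and separation, in which an error $\eps$ is allowed. Neither a manifold nor Clifford relations are assumed. We construct a closed smooth Riemannian manifold, a Clifford module and a Dirac operator which reproduce the matrices to within $\eps^\theta$ at all energies below $\eps^{-\theta}$. The exponent depends only on $m$, and no estimate depends on the size of the matrices. Conversely, truncating the Dirac operator and isometric coordinates of any closed spin manifold at energy $\Lambda$ gives such data with $\eps=O(1/\Lambda)$, and the construction returns that manifold.

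The points of the manifold are positions at which a matrix harmonic oscillator reaches its ground energy, and the spinors are its ground states. One polynomial relation, together with a real structure and minimal multiplicity, singles out the Dirac operator of a spin structure. The diffeomorphism type becomes a locally constant function on an explicit set of matrices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Connes' reconstruction theorem \cite{C13} recovers a compact manifold from a commutative spectral triple $(A,H,D)$ obeying a short list of axioms. Its force is that no manifold appears among the hypotheses. But it consumes infinitely much information. The axioms are exact identities and asymptotic statements about the whole spectrum of $D$, and in positive dimension no finite matrices satisfy them.

Connes and van Suijlekom \cite{CvS21}, following \cite{DLM14}, proposed to do geometry with a finite part of the spectrum, an operator system taking the place of the algebra (see also \cite[\S 16.12]{CK26}). Their long-term aim is a model of quantum gravity built on truncations of the geometries of \cite{CCM15}. Such a model has to sum over matrices which come with no manifold attached, as already happens in \cite{BG16}. This leads to the following problem:
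\begin{quote}
{\em can one tell from finitely many matrices alone that they are a truncated Riemannian spin manifold, and can one rebuild the manifold and its Dirac operator from them?}
\end{quote}

Work since \cite{CvS21} has mostly gone in the opposite direction, starting from a known space and studying its truncations. Gromov--Hausdorff convergence has been proved for the circle \cite{vS21}, for tori \cite{LvS24}, for noncommutative tori \cite{BGS26} and, with other seminorms, for compact groups and quantum groups \cite{GEvS,Rie23}. On the other hand, F\"urst, Hekkelman and Leimbach \cite{FHL26} showed that for generic metrics the compression of all continuous functions to low Laplace eigenspaces has infinite diameter. This is one reason to keep only finitely many functions. Closest to our problem is the work of Glaser and Stern \cite{GS21}, who recover points and distances from localized states of a truncation. There, as in the stability theory of inverse spectral problems \cite{AKKLT}, the data are assumed to come from a manifold. We know of no earlier theorem which produces a manifold and its Dirac operator from approximate identities between finite matrices.

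Theorem \ref{thm:main} does this, with an error which is a power of the error in the identities. The construction rests on the positive matrices
\begin{equation}\label{eq:L}
L_x=r^2D^2+r^{-2}\sum_{a=1}^m(X_a-x_a)^2,\qquad x\in\R^m,
\end{equation}
where $r$ is the resolution. We prove that:
\begin{itemize}
\item states of small $L_x$-energy obey canonical commutation relations and Clifford relations in $d$ dimensions, up to a small error;
\item their barycentres fill out a smooth closed $d$-dimensional manifold $M$;
\item the ground spaces of the $L_x$ form a Clifford module $S$ over $M$;
\item superposition of ground states is almost unitary from the low-energy sections of $S$ onto the low-energy part of $H$, and almost intertwines a Dirac operator with $D$.
\end{itemize}

Several ideas are borrowed. Locating a space by ground states of matrices depending on a point is a familiar device in matrix models \cite{BD12,Ish15,Ste21}. That regularity should force Clifford relations goes back, in the exact setting, to \cite{C13}. The passage from an almost flat set to a smooth manifold is a theorem of Fefferman, Ivanov, Kurylev, Lassas and Narayanan \cite{FIKLN}. The form of our conclusion is modelled on Post's quasi-unitary equivalence \cite{Post}.

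Two limitations should be stated. First, our conditions are not Connes' axioms word for word. We keep order one and regularity, and replace the others by two conditions which make sense for matrices. These ask that the $X_a$ behave as the coordinates of an isometric embedding, which by Nash's theorem \cite{Nash} excludes no manifold. Second, we do not compute the exponent $\theta$.

Section \ref{sect:prelim} gives the conditions, examples and the statement of the theorem. Section \ref{sect:local} develops the algebra of localized states. In Section \ref{sect:manifold} we build the manifold and the Clifford module, and in Section \ref{sect:dirac} the Dirac operator. Section \ref{sect:conseq} draws consequences for spectra, spin structures and topology, and Section \ref{sect:outlook} lists some open questions.

\section{Preliminaries on truncated geometries}\label{sect:prelim}

\subsection{Submanifolds and reach}
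Let $M\subset\R^m$ be a closed (compact, boundaryless) smooth submanifold of dimension $d$, with the induced metric. Let $q_x$ be the orthogonal projection onto $T_xM$. By \cite[Theorem 4.18]{Fed59}, $M$ has {\em reach} at least $\tau$ if and only if
\begin{equation}\label{eq:federer}
|(1-q_x)(y-x)|\le |y-x|^2/2\tau,\qquad x,y\in M.
\end{equation}
In that case the second fundamental form is bounded by $1/\tau$ and distinct components are at least $2\tau$ apart. In balls of radius $\tau/C$, $M$ is a graph over its tangent plane, and intrinsic and Euclidean distances are comparable. Unless otherwise stated, $C$ denotes constants depending only on $m$.

\begin{lma}\label{lma:close}
Let $M,M'\subset\R^m$ be closed $d$-dimensional submanifolds of reach at least $\tau$, at Hausdorff distance at most $\beta\tau$, with $\beta\le 1/C$. Then the nearest point map $M\to M'$ is a diffeomorphism with bi-Lipschitz constant at most $1+C\sqrt\beta$.
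\end{lma}
\proof
Move from $x\in M$ a distance $\sqrt\beta\,\tau$ along a geodesic, and apply \eqref{eq:federer} to the images in $M'$ of the two end points. This shows that the tangent planes at $x$ and at its image make an angle at most $C\sqrt\beta$. So the map is a local diffeomorphism with the stated bounds. Two points with the same image are within $2\beta\tau$ of each other and differ by a vector almost normal to $M$, so they coincide by \eqref{eq:federer}. The image is open and closed and meets every component.
\endproof

We will use the following solution of the geometric Whitney problem.

\begin{thm}[{\cite[Theorem 2]{FIKLN}}]\label{thm:whitney}
Let $\Sigma\subset\R^m$ and $0<\beta<R/C$. Suppose that through each $x\in\Sigma$ there is an affine $d$-plane $F_x$ such that $\Sigma\cap B(x,R)$ and $F_x\cap B(x,R)$ are at Hausdorff distance at most $\beta$. Then there is a smooth $d$-dimensional submanifold $M$, without boundary and closed in $\R^m$, at Hausdorff distance at most $5\beta$ from $\Sigma$, with reach at least $R/3$ and second fundamental form at most $C\beta/R^2$. The tangent plane at the point of $M$ nearest to $x\in\Sigma$ makes an angle at most $C\beta/R$ with $F_x$.
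\end{thm}

\subsection{Dirac operators}
A {\em Clifford module} over $M$ is a Hermitian bundle $S$ with self-adjoint endomorphisms $c(v)$, linear in $v\in TM$, such that $c(v)^2=|v|^2$. A {\em Clifford connection} is a Hermitian connection for which $c$ is parallel. Its {\em Dirac operator} is $-i\sum_\mu c(e_\mu)\nabla_{e_\mu}$, where $(e_\mu)$ is an orthonormal frame. Let $v_a$ be the gradient of the coordinate $x_a$ on $M$. Put $c_a=c(v_a)$ and
\[
\Theta(T)=\sum_a c_aTc_a+(d-2)T .
\]

\begin{lma}\label{lma:theta}
Let $D_0$ be the Dirac operator of a Clifford connection.\newline
$(i)$~$\sum_ac_a^2=d$ and $\Theta(D_0)=0$.\newline
$(ii)$~On endomorphisms of $S$, the map $\Theta$ is diagonalizable with eigenvalues among $-2,0,\dots,2d-2$. If $V$ is a smooth self-adjoint endomorphism with $\Theta(V)=0$, then $D_0+V$ is again the Dirac operator of a Clifford connection.
\end{lma}
\proof
$(i)$~We have $\sum_a v_a\otimes v_a=\sum_\mu e_\mu\otimes e_\mu$. Also $\sum_av_a\otimes\nabla v_a=0$, because the second fundamental form takes normal values. Now use $\sum_\mu c(e_\mu)c(v)c(e_\mu)=(2-d)c(v)$.\newline
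$(ii)$~The maps $V\mapsto c(e_\mu)Vc(e_\mu)$ are commuting involutions, and $\Theta$ is their sum plus $d-2$. The kernel of $\Theta$ is spanned by the joint eigenspaces with exactly one sign $+$. So $V=\sum_\mu c(e_\mu)B(e_\mu)$ for a one-form $B$ with self-adjoint values commuting with $c$. Add $iB$ to the connection.
\endproof

\subsection{The conditions at finite cutoff}
Let $H$ be a finite-dimensional Hilbert space and let $D,X_1,\dots,X_m$ be self-adjoint operators on it. With $E=\mathrm{span}\{1,X_a\}$, this is an operator system spectral triple $(E,H,D)$ in the sense of \cite{CvS21}. Put
\[
\Gamma_a=i[D,X_a],\qquad G_{ab}=\tfrac12(\Gamma_a\Gamma_b+\Gamma_b\Gamma_a),\qquad \delta(T)=[|D|,T].
\]
A truncation cannot satisfy identities near its cutoff, so errors are measured with weights:
\[
\|\psi\|_s=\|(1+|D|)^s\psi\|,\qquad \|T\|_-=\|(1+|D|)^{-1}T(1+|D|)^{-1}\|.
\]
We write $\langle T\rangle_\psi=\langle\psi,T\psi\rangle$. On $H\otimes H$ define
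\[
\Delta_a=X_a\otimes1-1\otimes X_a,\qquad \rho=\sum_a\Delta_a^2,\qquad \nu_a=\Delta_a-\sum_b(G_{ab}\otimes1)\Delta_b .
\]

\begin{defn}\label{defn:axioms}
Let $1\le d\le m$, $K\ge2$, $N\in\N$ and $\eps>0$. We call $(X,H,D)$ an {\em $\eps$-geometry} of dimension $d$ with bounds $(K,N)$ if, for all $a,b$:
\begin{enumerate}
\item[(A1)] {\em Order one.} $\|[X_a,X_b]\|_-\le\eps$ and $\|[\Gamma_a,X_b]\|_-\le\eps$.
\item[(A2)] {\em Regularity.} $\|\delta^k(X_a)\|\le K$ and $\|\delta^k(\Gamma_a)\|\le K$ for $0\le k\le N$.
\item[(A3)] {\em Dimension.} For some operator $\Phi$ with $\|\Phi\|\le K$,
\[
\Big\|\sum_a\Gamma_a^2-d\Big\|_-\le\eps,\qquad \Big\|\sum_a\Gamma_aD\Gamma_a+(d-2)D-\Phi\Big\|_-\le\eps .
\]
\item[(A4)] {\em Separation.} For all $\psi,\phi\in H$,
\[
|\langle\nu_a\rangle_{\psi\otimes\phi}|\le K\langle\rho\rangle_{\psi\otimes\phi}+\eps\|\psi\|_1^2\|\phi\|_1^2 .
\]
\end{enumerate}
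It is {\em pure} if one can take $\Phi=0$. A {\em grading} is a self-adjoint unitary $\gamma$ which commutes with the $X_a$ and anticommutes with $D$. A {\em real structure} is an antiunitary $J$ which commutes with the $X_a$ and satisfies $J^2=\pm1$, $JD=\pm DJ$ and, if there is a grading, $J\gamma=\pm\gamma J$.
\end{defn}

\begin{rem}
The second part of (A3) says that the $X_a$ see every direction in which $D$ differentiates. Without it $D$ could belong to a product of two manifolds, with the $X_a$ living on one factor. Condition (A4) is the matrix form of \eqref{eq:federer}, and takes the place of Connes' finiteness axiom. Without it one could immerse two sheets so that they coincide on an open set and couple them there by a potential, which gives a branched space.
\end{rem}

\begin{prop}\label{prop:trunc}
Let $M_0\subset\R^m$ be a closed $d$-dimensional submanifold. Let $\mathcal D$ be the Dirac operator of a Clifford connection over $M_0$, plus a smooth self-adjoint potential $V$. Put $P_\Lambda=\one_{[-\Lambda,\Lambda]}(\mathcal D)$. For every $N$ there are constants $K,C_0$ such that, for all $\Lambda\ge1$,
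\[
H=\ran P_\Lambda,\qquad D=P_\Lambda\mathcal D,\qquad X_a=P_\Lambda x_aP_\Lambda
\]
is an $\eps$-geometry of dimension $d$ with bounds $(K,N)$ and $\eps=C_0/\Lambda$. It is pure if $V=0$.
\end{prop}
\proof
We have $\Gamma_a=P_\Lambda c_aP_\Lambda$, and $\delta$ commutes with compression. Since $|\mathcal D|$ is a first-order pseudodifferential operator with scalar principal symbol, (A2) follows. The operators $x_a$ and $c_a$ are bounded on the first Sobolev space, and $\|(1-P_\Lambda)\psi\|\le\|\psi\|_1/\Lambda$. Hence, in the matrix coefficient between $\psi$ and $\psi'$ of any product occurring in (A1), (A3) or (A4), the inner projections can be removed at the cost of a constant times $\|\psi\|_1\|\psi'\|_1/\Lambda$. Without the projections the conditions hold exactly, by Lemma \ref{lma:theta}$(i)$ and \eqref{eq:federer}. Here $\Phi=P_\Lambda\Theta(V)P_\Lambda$.
\endproof

\begin{ex}
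Let $H$ have basis $e_k$, $k\in\Z/n\Z$, and put $\vartheta=2\pi/n$. Let $X_1+iX_2$ be the cyclic shift and let $De_k=\vartheta^{-1}\sin(\vartheta k)e_k$. This is the naive lattice Dirac operator on the circle. With $Be_k=\cos(\vartheta k)e_k$ we have $B^2=1-\vartheta^2D^2$. Up to errors of norm $O(1/n)$, $B$ commutes with the $X_a$, $\Gamma_1=-X_2B$ and $\Gamma_2=X_1B$. One checks from this that the triple is a pure $\eps$-geometry of dimension one, with $\eps=O(1/n)$. The modes near $k=0$ and those near $k=n/2$ both have low energy. So the theorem below returns a circle carrying a bundle of rank two: it detects fermion doubling.
\end{ex}

\subsection{The reconstruction theorem}

\begin{thm}\label{thm:main}
For every $m$ there is an integer $N$ with the following property. Let $(X,H,D)$ be an $\eps$-geometry of dimension $d$ with bounds $(K,N)$, and let
\[
\eps^{1/N}\le r\le K^{-N},\qquad \eta=r^{1/3}.
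\]
Define $L_x$ by \eqref{eq:L}. Then there is a closed smooth $d$-dimensional submanifold $M\subset\R^m$, of reach at least $1/(NK)$, such that the following hold.\newline
$(i)$~For $x\in M$, the matrix $L_x$ has eigenvalues in $[d-\eta,d+\eta]$ and no others in $[0,d+1]$. Every $x\in\R^m$ for which $L_x$ has an eigenvalue at most $\log(1/r)$ lies within $\eta$ of $M$.\newline
$(ii)$~The spaces $S_x=\ran\one_{[0,d+1]}(L_x)\subset H$ form a smooth bundle $S$ over $M$. It carries a Clifford module structure and an operator $D_M$, which is the Dirac operator of a Clifford connection plus a smooth self-adjoint potential, such that
\[
U:L^2(M,S)\to H,\qquad U\sigma=(4\pi r^2)^{-d/4}\int_M\sigma(x)\,dx,
\]
satisfies $\|U\|\le1+\eta$ and
\begin{gather}
\|\psi-UU^*\psi\|\le\eta\|\psi\|_1,\qquad \|\sigma-U^*U\sigma\|\le\eta\|\sigma\|_1,\label{eq:main1}\\
\|X_aU-Ux_a\|\le\eta,\qquad \|\Gamma_aU-Uc_a\|\le\eta,\label{eq:main2}\\
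|\langle\psi,(DU-UD_M)\sigma\rangle|\le\eta\|\psi\|_1\|\sigma\|_1 .\label{eq:main3}
\end{gather}
Here $\psi\in H$, $\sigma$ is in the domain of $D_M$, and $\|\sigma\|_1=\|(1+|D_M|)\sigma\|$.\newline
$(iii)$~If the $\eps$-geometry is pure, the potential is zero. A given grading and real structure restrict to $S$, and have the same commutation relations with $D_M$ as with $D$.
\end{thm}

Thus for $\eps\le K^{-N^2}$ one can take $\eta=\eps^{1/3N}$. The manifold may be disconnected. By \eqref{eq:main1} it is non-empty as soon as $D$ has an eigenvalue of modulus less than $\eta^{-1}-1$. If the theorem holds for one $N$, it holds for all larger $N$. The proof occupies the next three sections.

\section{Localized states}\label{sect:local}

\subsection{Asymptotic conventions}
Suppose that the theorem fails for some $m$. Choose a counterexample for each $N$, and pass to a subsequence along which $d$ is constant. From now on every number, point, vector and operator is a sequence indexed by $N$, and the index is suppressed. We will show that the conclusion holds for large $N$, which is a contradiction.

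We write $a\lesssim b$ if, for every $\tau>0$, one has $a\le r^{-\tau}b$ for large $N$. A quantity is $O(r^j)$ if its norm is $\lesssim r^j$, and $O(r^\infty)$ if this holds for all $j$. The hypotheses give
\[
r\to0,\qquad K\lesssim1,\qquad \eps=O(r^\infty),
\]
and any fixed order of regularity is available for large $N$. We use two elementary principles.
\begin{enumerate}
\item[(U)] An estimate which holds for every sequence of choices from a given sequence of sets holds uniformly on those sets. Indeed, one may make a nearly worst choice for each $N$.
\item[(D)] If a statement involving $r^{-\tau}$ holds for large $N$ for each fixed $\tau>0$, then it holds with $r^{-\tau}$ replaced by some sequence $\lesssim1$. Indeed, one may let $\tau$ tend to zero slowly.
\end{enumerate}

For $s\in\N$ we have $(1+|D|)^sT=\sum_k\binom sk\delta^k(T)(1+|D|)^{s-k}$. So $X_a$ and $\Gamma_a$ have operator norm $\lesssim1$ with respect to each $\|\cdot\|_s$. The same is true for the norms defined with $r|D|$ in place of $|D|$.

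Call $\psi$ {\em tempered} if for each $s$ there is a $j$ with $\|\psi\|_s\lesssim r^{-j}$. Write $T\equiv T'$ if $\|(T-T')\psi\|_s=O(r^\infty)$ for all $s$ and all tempered $\psi$. This relation is compatible with multiplication on either side by $X_a$, $D$ and $r^{-1}$. From (A1) and $\|\phi\|_s^2\le\|\phi\|_{-1}\|\phi\|_{2s+1}$ we get
\begin{equation}\label{eq:comm}
[X_a,X_b]\equiv0,\qquad [\Gamma_a,X_b]\equiv0 .
\end{equation}

\subsection{The local algebra}
Fix a point $x$ with $|x|\le1/r$, and put
\[
Y_a=(X_a-x_a)/r,\qquad Z=rD,\qquad P_a=\tfrac12(Z\Gamma_a+\Gamma_aZ).
\]
Then $\Gamma_a=i[Z,Y_a]$ and $L=L_x=Z^2+\sum_aY_a^2$. We write $Y^x$ when the point matters, and $Y_v=\sum_av^aY_a$ for a vector $v=(v^a)\in\R^m$; similarly $P_v$ and $\Gamma_v$. Let $\A$ be the $*$-algebra of polynomials in the $Y_a$ and $Z$ of bounded degree and with coefficients $\lesssim1$.

\begin{defn}
A vector $\psi$ is {\em localized at $x$} if $\|L^k\psi\|\lesssim1$ for all $k\ge0$. An operator $T$ is $\cO(r^j)$ if $r^{-j}T$ preserves the vectors localized at $x$.
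\end{defn}

Bounded functions of $L$ are $\cO(1)$. A unit eigenvector of $L$ with eigenvalue $\lesssim1$ is localized.

\begin{lma}\label{lma:local}
$(i)$~Localized vectors are tempered, and every element of $\A$ is $\cO(1)$. Points at distance $\lesssim r$ have the same localized vectors.\newline
$(ii)$~An element $T\in\A$ is $\cO(r)$ if and only if $\langle T\rangle_\psi=O(r)$ for all localized $\psi$. These elements form a two-sided $*$-ideal of $\A$.
\end{lma}
\proof
$(i)$~We have $D^2=r^{-2}(L-\sum Y_a^2)$, and $L\psi$ is localized when $\psi$ is. Induction on $s$ shows that localized vectors are tempered.

Give $Y_a$ and $Z$ degree one and $\Gamma_a$ degree zero. By \eqref{eq:comm} we can move the $Y_a$ to the right. So a word of degree $k$ in these letters is $\equiv$ a linear combination of terms $wY^\alpha$, where $w$ is a word in $Z$ and the $\Gamma_a$ of degree $j\le k-|\alpha|$. Moreover $\|w\phi\|\lesssim\|(1+|Z|)^j\phi\|$. Hence all words of degree at most $k$ map localized vectors to vectors of norm $\lesssim1$, provided that the monomials $W=Z^jY^\alpha$ with $j+|\alpha|\le k$ do.

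We prove the latter by induction on $k$. The commutators
\[
[L,Z]=i\sum_a(Y_a\Gamma_a+\Gamma_aY_a),\qquad [L,Y_a]\equiv-2iP_a
\]
have degree one, so $[L,W]$ is $\equiv$ a combination of words of degree at most $k$. For localized $\psi$ the induction hypothesis gives
\[
\|ZW\psi\|^2+\sum_a\|Y_aW\psi\|^2=\langle W\psi,WL\psi\rangle+\langle W\psi,[L,W]\psi\rangle\lesssim1,
\]
which is the next step. Now $L^kT\in\A$ for $T\in\A$, so $T=\cO(1)$. Finally, $L_y\in\A$ if $|y-x|\lesssim r$.\newline
$(ii)$~If the condition holds, polarization gives $\langle\phi,T\psi\rangle=O(r)$ for localized $\phi,\psi$. Suppose that $r^{-\beta}T\psi$ is localized, as it is for $\beta=0$. Then
\[
\|L^kT\psi\|^2=\langle L^{2k}T\psi,T\psi\rangle\lesssim r^{\beta+1},
\]
so $\beta$ can be replaced by $(\beta+1)/2$. Thus every $\beta<1$ is allowed, and by the definition of $\lesssim$ so is $\beta=1$. The rest is immediate.
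\endproof

\subsection{Emergence of the Clifford relations}
We regard $G$ as an $m\times m$ matrix, and $Y,P,\Gamma$ as column vectors, with entries in $\A$.

\begin{prop}\label{prop:relations}
The following hold modulo $\cO(r)$.\newline
$(i)$~The elements $Z^2$, $P_a$ and $G_{ab}$ commute with $Z$ and with every $\Gamma_c$. Moreover $i[P_a,Y_b]=G_{ab}$ and $[G_{ab},Y_c]=0$.\newline
$(ii)$~$Z=\sum_a\Gamma_aP_a$, $\;Z^2=\sum_aP_a^2$, $\;GP=P$, $\;G\Gamma=\Gamma$, $\;G^2=G$ and $\tr G=d$.
\end{prop}
\proof
We work in $\A/\cO(r)$.\newline
$(i)$~Let $\mathcal B$ be the subalgebra generated by $Z$ and the $\Gamma_a$. We have
\[
[Z^2,\Gamma_a]=r\big(|Z|\delta(\Gamma_a)+\delta(\Gamma_a)|Z|\big),
\]
so by Lemma \ref{lma:local}$(ii)$ the element $Z^2$ is central in $\mathcal B$. The derivation $\partial_a=i[\,\cdot\,,Y_a]$ sends $Z$ to $\Gamma_a$ and kills the $\Gamma_b$. It therefore preserves $\mathcal B$, and hence also the centre of $\mathcal B$. Now $\partial_aZ^2=2P_a$, $\partial_bP_a=G_{ab}$ and $\partial_cG_{ab}=0$.\newline
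$(ii)$~By (A3) and Lemma \ref{lma:local}$(ii)$ we have $\sum\Gamma_a^2=d$ and $\sum\Gamma_aZ\Gamma_a=(2-d)Z$. The first identity says that $\tr G=d$, and together they give $\sum\Gamma_aP_a=Z$. Anticommuting this with $Z$ and with $\Gamma_b$ gives $Z^2=\sum P_a^2$ and $P=GP$. Applying $\partial_c$ to $Z=\sum\Gamma_aP_a$ and to $P=GP$ gives $\Gamma=G\Gamma$ and $G=G^2$.
\endproof

\begin{defn}
The point $x$ is {\em centred}, with projection $q$, if some unit vector is localized at $x$, $q$ is an orthogonal projection of rank $d$ in $\R^m$, and $G=q$ and $Y=qY$ modulo $\cO(r)$.
\end{defn}

At a centred point we also have $P=qP$ and $\Gamma=q\Gamma$ modulo $\cO(r)$. A point remains centred if we move it by a vector in $\ran q$ of length $\lesssim r$, or by any vector of length $\lesssim r^2$. We may also change $q$ by $O(r)$. The {\em barycentre} of a unit vector $\phi$ is the point $(\langle X_a\rangle_\phi)_a$.

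\begin{prop}\label{prop:centred}
The barycentre of a localized unit vector $\phi_0$ is centred. One can take for $q$ a projection nearest to the matrix $g=(\langle G_{ab}\rangle_{\phi_0})$.
\end{prop}
\proof
The barycentre is at distance $\lesssim r$ from the point of localization, so we may take it as $x$. Then $\langle Y_a\rangle_{\phi_0}=0$. For localized $\psi,\phi$, dividing (A4) by $r$ gives
\[
\big\langle((1-G)Y)_a\big\rangle_\psi\,\|\phi\|^2-\sum_b\big\langle(1-G)_{ab}\big\rangle_\psi\langle Y_b\rangle_\phi=O(r).
\]
Taking $\phi=\phi_0$ shows that $(1-G)Y=\cO(r)$. So the sum over $b$ is $O(r)$ for all localized $\psi,\phi$. By polarization in $\phi$ we may replace $\langle Y_b\rangle_\phi$ in it by
\[
i\langle P_c\phi_0,Y_b\phi_0\rangle-i\langle\phi_0,Y_bP_c\phi_0\rangle=g_{bc}+O(r).
\]
Thus $(1-G)g=\cO(r)$. Taking expectations in $\phi_0$, the real symmetric matrix $g$ satisfies $g^2=g+O(r)$ and $\tr g=d+O(r)$. So $g=q+O(r)$ for a projection $q$ of rank $d$. Modulo $\cO(r)$ we have $Gq=q$ and, taking adjoints, $qG=q$.

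Put $G'=G-q$. Modulo $\cO(r)$ we have $G'^2=G'$ and $\tr G'=0$, so $\sum_{a,b}(G'_{ab})^2=\cO(r)$. Therefore $\|G'_{ab}\psi\|^2\lesssim r$ for localized $\psi$, and
\[
\langle G'_{ac}\rangle_\psi=\sum_b\langle G'_{ab}\psi,G'_{bc}\psi\rangle+O(r)=O(r).
\]
Hence $G=q$, and then $Y=GY=qY$, modulo $\cO(r)$.
\endproof

\subsection{The harmonic oscillator}
Put $\Pi=\Pi_x=\one_{[0,d+1]}(L_x)$ and $A_a=Y_a+iP_a$.

\begin{prop}\label{prop:osc}
Let $x$ be centred.\newline
$(i)$~We have $\Pi\ne0$ and $(L-d)\Pi=O(r)$, and $L$ has no spectrum in $[d+\frac14,d+\frac54]$.\newline
$(ii)$~Modulo $\cO(r)$,
\[
L=d+\sum_aA_a^*A_a,\qquad A_a\Pi=0,\qquad \Pi Y_a\Pi=0,\qquad (1-\Pi)\Gamma_a\Pi=0 .
\]
$(iii)$~For $|v|\le1$, the derivative of $\Pi_x$ with respect to $x$ satisfies, modulo $\cO(r)$,
\[
r(\partial_v\Pi)\Pi=Y_v\Pi=-iP_v\Pi .
\]
\end{prop}
\proof
Modulo $\cO(r)$, Proposition \ref{prop:relations} and $G=q$ give $L=d+\sum A_a^*A_a$ and
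\[
[L,Y_a]=-2iP_a,\quad [L,P_a]=2iY_a,\quad [L,A_a]=-2A_a,\quad [L,\Gamma_a]=0 .
\]
$(i)$~The lowest eigenvalue $\lambda_1$ is $\lesssim1$, since there is a localized unit vector. Let $\psi$ be a unit eigenvector with eigenvalue $\lambda\le\lambda_1+\frac32$. Then $(L-\lambda+2)A_a\psi=O(r)$ and $L-\lambda+2\ge\frac12$. So $A_a\psi=O(r)$, whence $\lambda=d+O(r)$.\newline
$(ii)$~By $(i)$ we have $(L-d+2)A_a\Pi=\cO(r)$ and $(L-d)\Gamma_a\Pi=\cO(r)$. Apply the bounded functions $(L-d+2)^{-1}$ and $(L-d)^{-1}(1-\Pi)$ of $L$. For the remaining identity use $2Y_a=A_a+A_a^*$.\newline
$(iii)$~The projection $\Pi_x$ is smooth in $x$ because of the gap in $(i)$. Put $B=r(\partial_v\Pi)\Pi$, so that $B=(1-\Pi)B\Pi$. Differentiating $[L,\Pi]=0$ and using $r\partial_vL=-2Y_v$ gives
\[
(L-d)B=2(1-\Pi)Y_v\Pi+B(L-d)\Pi .
\]
Hence $\|L^kB\|\le2\|L^kY_v\Pi\|+\|L^kB\|\,\|(L-d)\Pi\|$. So $B=\cO(1)$, and the last term of the displayed equation is $\cO(r)$. On the other hand $(L-d)Y_v\Pi=-2iP_v\Pi=2Y_v\Pi$ modulo $\cO(r)$. Therefore $B=(1-\Pi)Y_v\Pi+\cO(r)=Y_v\Pi+\cO(r)$.
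\endproof

In particular, if $x$ is centred, then the barycentre of each unit vector in $\ran\Pi_x$ is $x+O(r^2)$.

\section{The manifold and its Clifford module}\label{sect:manifold}

\subsection{The space of points}
Let $\Sigma$ be the set of barycentres of unit eigenvectors of the matrices $L_y$, $y\in\R^m$, with eigenvalue at most $d+1$. It is bounded. By Proposition \ref{prop:centred}, each $x\in\Sigma$ is centred, with a projection which we denote by $q_x$.

\begin{prop}\label{prop:manifold}
There is a closed smooth $d$-dimensional submanifold $M\subset\R^m$ of reach at least $1/(CK)$, such that each $x\in M$ is centred, with $q$ the projection onto $T_xM$. If $L_x$ has an eigenvalue $\lesssim1$, then $\dist(x,M)\lesssim r$.
\end{prop}
\proof
Let $x,y\in\Sigma$, and apply (A4) to unit vectors $\psi\in\ran\Pi_x$ and $\phi\in\ran\Pi_y$. We have $\langle\rho\rangle_{\psi\otimes\phi}\le(|x-y|+O(r))^2$ and
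\[
\langle\nu_a\rangle_{\psi\otimes\phi}=\big\langle\big((1-G)(rY^x+x-y)\big)_a\big\rangle_\psi+O(r^2).
\]
Since $(1-G)Y^x$ and $G-q_x$ are $\cO(r)$ at $x$, there is by (U) an $h\lesssim1$ with
\begin{equation}\label{eq:flat1}
|(1-q_x)(y-x)|\le\sqrt m\,K|y-x|^2+hr(|y-x|+r),\qquad x,y\in\Sigma .
\end{equation}

Next let $x\in\Sigma$ and $t\in\ran q_x$ with $|t|\lesssim r$. Then $x+t$ is centred. The barycentre $y\in\Sigma$ of a lowest eigenvector of $L_{x+t}$ satisfies
\begin{equation}\label{eq:flat2}
y=x+t+O(r^2),\qquad q_y=q_x+O(r).
\end{equation}
The second relation holds because both projections agree with $G$ modulo $\cO(r)$. Enlarge $h$, keeping $1\le h\lesssim1$, so that $|y-x-t|\le hr^2$ whenever $|t|\le r$. Put $R=hr$.

Given $t\in\ran q_x$ with $|t|\le R$, take $y$ as in \eqref{eq:flat2}. Then take $y'\in\Sigma$ within $hr^2$ of $y+t'$, where $t'=q_y(x+t-y)=O(r^2)$. We get
\[
q_x(y'-x-t)=q_x(y'-y-t')+q_x(1-q_y)(y-x-t),
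\]
which has norm at most $hr^2+O(r^3)\le2R^2$. Together with \eqref{eq:flat1} this gives $|y'-x-t|\le CKR^2$. By shortening $t$ by $CKR^2$ if necessary, we can keep $y'$ inside $B(x,R)$. This and \eqref{eq:flat1} verify the hypothesis of Theorem \ref{thm:whitney}, with $F_x=x+\ran q_x$ and $\beta=CKR^2$.

Let $M$ be the resulting manifold. Its second fundamental form is at most $CK$. Each of its points is within $CKR^2\lesssim r^2$ of some $x\in\Sigma$, and the tangent projection there is within $CKR\lesssim r$ of $q_x$. So the points of $M$ are centred, as stated. Inequality \eqref{eq:federer} holds with $\tau=1/(CK)$. For pairs at distance at least $R/10$ it follows from \eqref{eq:flat1}. For closer pairs it follows from the bound on the second fundamental form, because the reach is at least $R/3$.

Finally, suppose that $L_x$ has an eigenvalue $\lesssim1$. Then $|x|\lesssim1$, and a corresponding unit eigenvector is localized at $x$. Its barycentre is centred and at distance $\lesssim r$ from $x$. Every centred point is within $O(r^2)$ of $\Sigma$.
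\endproof

With Proposition \ref{prop:osc}$(i)$, this proves part $(i)$ of Theorem \ref{thm:main}. Since $M$ lies in a ball of radius $CK$, the bound on the reach gives $\mathrm{vol}(M\cap B(x,s))\lesssim s^d$, uniformly in $x$ and $s$.

\subsection{The bundle of ground states}
The spaces $S_x=\ran\Pi_x$ form a smooth subbundle $S$ of $M\times H$. Let $\nabla=\Pi\circ\partial$ be its Grassmann connection.

\begin{prop}\label{prop:bundle}
There are a Clifford module structure $c$ and a Clifford connection $\nabla^0$ on $S$ such that, uniformly on $M$,
\[
\Gamma_a\Pi=c_a\Pi+\cO(r),\qquad \nabla c=O(1),\qquad \nabla^0-\nabla=O(1).
\]
The Dirac operator $D_0$ of $\nabla^0$ satisfies
\begin{equation}\label{eq:garding}
\|\nabla\sigma\|\lesssim\|D_0\sigma\|+r^{-1/2}\|\sigma\| .
\end{equation}
A grading or real structure restricts to $S$, is parallel for $\nabla$, and has the same commutation relation with $D_0$ as with $D$.
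\end{prop}
\proof
For $v\in T_xM$ put $\tilde c(v)=\Pi\Gamma_v\Pi$. By Proposition \ref{prop:osc}$(ii)$ and $G=q+\cO(r)$, the $\tilde c(v)$ satisfy the Clifford relations up to $O(r)$. If $\mathrm{II}$ is the second fundamental form, then
\[
(\nabla_u\tilde c)(v)=\Pi(\partial_u\Pi)(1-\Pi)\Gamma_v\Pi+\Pi\Gamma_v(1-\Pi)(\partial_u\Pi)\Pi+\Pi\Gamma_{\mathrm{II}(u,v)}\Pi .
\]
This is $O(1)$, because $\partial\Pi=O(r^{-1})$ and $(1-\Pi)\Gamma_v\Pi=O(r)$.

We make the relations exact by the usual averaging argument. Let $\mathrm{Cl}_x$ be the complex Clifford algebra of $T_xM$, with the orthonormal basis $(e_I)$ formed from an orthonormal frame. Let $\ell$ be its left regular representation, and let $\tilde c_I$ be the antisymmetrized product of the $\tilde c(e_\mu)$, $\mu\in I$. The map
\[
\iota:S_x\to\mathrm{Cl}_x\otimes S_x,\qquad \iota\xi=2^{-d/2}\sum_Ie_I\otimes\tilde c_I^*\xi,
\]
does not depend on the frame. It satisfies $\iota^*\iota=1+O(r)$ and $\ell(v)\iota=\iota\tilde c(v)+O(r)$. So the average $2^{-d}\sum_I\ell(e_I)\iota\iota^*\ell(e_I)^*$, which commutes with $\ell$, is within $O(r)$ of the range projection of $\iota$. Let $p$ be its spectral projection for $(\frac12,\infty)$. Then $u=p\iota(\iota^*p\iota)^{-1/2}$ is an isometry onto $\ran p$, and $c(v)=u^*\ell(v)u$ satisfies the Clifford relations exactly.

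We have $c=\tilde c+O(r)$, so $\Gamma_a\Pi=\Gamma_{v_a}\Pi+\cO(r)=c_a\Pi+\cO(r)$. The functions used to define $c$ are holomorphic on fixed neighbourhoods of the relevant spectra. Hence $c$ is smooth and $\nabla c=O(1)$. Put
\[
\nabla^0_v=\nabla_v+2^{-d}\sum_Ic(e_I)\,(\nabla_vc)(e_I)^* .
\]
In a frame which is parallel along a curve, this is the average of the conjugates $c(e_I)\nabla_vc(e_I)^*$. So it is a Clifford connection.

By Proposition \ref{prop:osc}$(iii)$ the curvature of $\nabla$ is
\[
\Pi[\partial_v\Pi,\partial_w\Pi]\Pi=r^{-2}\big(\Pi[Y_v,Y_w]\Pi+O(r)\big)=O(r^{-1}).
\]
Let $D'=-i\sum c(e_\mu)\nabla_{e_\mu}=D_0+O(1)$. Then $\|D'\sigma\|^2-\|\nabla\sigma\|^2$ is the integral of $\frac12\sum_{\mu,\nu}\langle\nabla_{e_\mu}\sigma,[c(e_\mu),c(e_\nu)]\nabla_{e_\nu}\sigma\rangle$. Integration by parts bounds this by a quantity $\lesssim\|\sigma\|\|\nabla\sigma\|+r^{-1}\|\sigma\|^2$, which gives \eqref{eq:garding}.

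A grading or real structure commutes with each $L_x$, and conjugates $\tilde c$ to $\pm\tilde c$. The passage from $\tilde c$ to $c$ is equivariant under unitaries and antiunitaries. It is also equivariant under $\tilde c\mapsto-\tilde c$, by means of the parity automorphism of $\mathrm{Cl}_x$. The last assertion follows.
\endproof

\section{The Dirac operator}\label{sect:dirac}

\subsection{Superposition of ground states}
Put $\kappa=(4\pi r^2)^{-d/4}$. A {\em local family} is a measurable family $T=(T_x)_{x\in M}$ of operators on $H$ such that $\sup_x\|L_x^kT_x\|\lesssim1$ for every $k$. By (U), a family of the form $\cO(1)\Pi_x$ is local. Define
\[
U_T:L^2(M;H)\to H,\qquad U_T\phi=\kappa\int_MT_x\phi(x)\,dx .
\]
The map $U$ of the theorem is the restriction of $U_\Pi$ to sections of $S$.

\begin{lma}\label{lma:kernel}
Let $T$ be a local family.\newline
$(i)$~$\|U_T\|\lesssim1$.\newline
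$(ii)$~If $T$ is smooth and $T_x=T_x\Pi_x$, there is a smooth endomorphism $W=O(1)$ of $S$ such that
\[
\|U_T^*U\sigma-W\sigma\|\lesssim r(\|\nabla\sigma\|+\|\sigma\|).
\]
$(iii)$~For $T=\Pi$ one can take $W=1$, and $\|U\|\le1+O(r)$.
\end{lma}
\proof
$(i)$~The operators $Y^x_a$ and $Y^y_a$ differ by the scalar $(y_a-x_a)/r$. Expanding $T_x^*(Y^x_a-Y^y_a)^kT'_y$ and using Lemma \ref{lma:local}$(i)$, we get for any two local families and every $k$
\begin{equation}\label{eq:orth}
\|T_x^*T'_y\|\lesssim(1+|x-y|/r)^{-k}.
\end{equation}
Apply Schur's test to the kernel $\kappa^2T_x^*T_y$ of $U_T^*U_T$.\newline
$(ii)$~We have $U_T^*U\sigma(x)=\kappa^2\int T_x^*\sigma(y)\,dy$. By \eqref{eq:orth} and (D) there is an $R\lesssim r$ such that the complement of the geodesic ball $B_M(x,R)$ contributes an operator of norm $O(r^\infty)$. We may also assume that $e^{-R^2/8r^2}=O(r^\infty)$. Let $\tau_{yx}:S_x\to S_y$ be parallel transport for $\nabla$ along the shortest geodesic, and put
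\[
W(x)=\kappa^2\int_{B_M(x,R)}T_x^*\tau_{yx}\,dy .
\]
In exponential coordinates this is visibly smooth, and it is $O(1)$. The difference $|\sigma(y)-\tau_{yx}\sigma(x)|$ is at most the integral of $|\nabla\sigma|$ along the geodesic. The geodesic flow preserves Liouville measure, so the resulting error has $L^2$ norm $\lesssim\kappa^2R^{d+1}\|\nabla\sigma\|\lesssim r\|\nabla\sigma\|$.\newline
$(iii)$~For $|v|=1$ we have $(A_v^x)^*+A_v^y=2Y_v^y+v\cdot(y-x)/r$. By Proposition \ref{prop:osc}$(ii)$,
\[
\Pi_xY_v^y\Pi_y=-\frac{v\cdot(y-x)}{2r}\,\Pi_x\Pi_y+O(r).
\]
Let $y(t)$ be a geodesic from $x$ with unit velocity $v$, and put $f(t)=\Pi_x\tau_{y(t)x}$. By Proposition \ref{prop:osc}$(iii)$,
\[
f'=\Pi_x(\partial_v\Pi_y)\tau_{yx}=-\frac{v\cdot(y-x)}{2r^2}\,f+O(1).
\]
Since $|y(t)-x|$ increases for $t\le R$, we obtain $\Pi_x\tau_{yx}=e^{-|x-y|^2/4r^2}+O(r)$ on $B_M(x,R)$. The Gaussian has integral $\kappa^{-2}(1+O(r))$ over this ball, so $W=1+O(r)$. The same formula gives $\kappa^2\int\|\Pi_x\Pi_y\|\,dy\le1+O(r)$, and Schur's test bounds $\|U\|$.
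\endproof

\begin{lma}\label{lma:intertwine}
$(i)$~$X_aU-Ux_a$ and $\Gamma_aU-Uc_a$ are $O(r)$.\newline
$(ii)$~$\|\nabla U^*\psi\|\lesssim\|\psi\|_1$.\newline
$(iii)$~There is a smooth local family $T=T\Pi$ such that $DU=UD_0+U_T$ on smooth sections.
\end{lma}
\proof
$(i)$~These operators are $rU_T$ for the local families $Y_a\Pi$ and $r^{-1}(\Gamma_a-c_a)\Pi$.\newline
$(ii)$~For a smooth section $\sigma$, viewed as a function with values in $H$, we have $\partial_v\sigma=\nabla_v\sigma+(\partial_v\Pi)\sigma$. Proposition \ref{prop:osc}$(iii)$ and $P=qP+\cO(r)$ give
\[
r^{-1}P_a\sigma=i\partial_{v_a}\sigma-i\nabla_{v_a}\sigma+\cO(1)\sigma .
\]
Integrate over $M$. We have $\int\partial_{v_a}\sigma=-\int(\operatorname{div}v_a)\sigma$ and $\operatorname{div}v_a=O(1)$. So
\begin{equation}\label{eq:momentum}
r^{-1}P_aU=-iU\nabla_{v_a}+U_{T^a}
\end{equation}
for a smooth local family $T^a=T^a\Pi$. Take adjoints, and use $\|r^{-1}P_a\psi\|\lesssim\|\psi\|_1$ and $|\nabla\sigma|^2=\sum_a|\nabla_{v_a}\sigma|^2$.\newline
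$(iii)$~By Propositions \ref{prop:relations} and \ref{prop:bundle}, $D\Pi=\sum_ar^{-1}P_ac_a\Pi+\cO(1)$. Apply \eqref{eq:momentum} to the sections $c_a\sigma$. The operator $-i\sum_a\nabla_{v_a}\circ c_a$ differs from $D_0$ by a smooth endomorphism which is $O(1)$.
\endproof

\subsection{Completeness}
So far nothing prevents $H$ from containing low-energy vectors which the manifold does not see. We now exclude this.

\begin{prop}\label{prop:complete}
$\|\psi-UU^*\psi\|\lesssim r^{1/2}\|\psi\|_1$.
\end{prop}
\proof
We first prove the following claim: if $\|\psi\|_1\lesssim1$, then
\begin{equation}\label{eq:onto}
\psi=U\sigma+O(r^{1/2})\quad\text{for some section with }\|\sigma\|\lesssim1 .
\end{equation}
At the cost of $O(r)$ we may assume that $\psi\in\ran\one_{[-1,1]}(Z)$.

{\em Step 1: a resolution of $\psi$ over $\R^m$.} Let $f(y)=\int\hat f(\xi)e^{i\xi\cdot y}d\xi$ be a fixed polynomial times the Gaussian $g(y)=e^{-|y|^2/2}$. Define $f(Y^x)=\int\hat f(\xi)e^{i\xi\cdot Y^x}d\xi$. The operators $e^{i\xi\cdot X/r}$ are unitary, so Plancherel's theorem and Fourier inversion in $x$ give the exact formulas
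\begin{equation}\label{eq:plancherel}
r^{-m}\!\int\|f(Y^x)\phi\|^2dx=\|f\|_{L^2}^2\|\phi\|^2,\qquad r^{-m}\!\int f(Y^x)\phi\,dx=\Big(\int f\Big)\phi .
\end{equation}
Integration by parts in $\xi$ bounds $\|f(Y^x)\|$ by a constant times $(K/|x|)^k$, for every $k$. So, up to $O(r^\infty)$, we may restrict $x$ to $\Omega=\{|x|\le1/r\}$.

For $u=e^{i\xi\cdot Y}$, Duhamel's formula reads
\[
[T,u]=\int_0^1e^{it\xi\cdot Y}\,i[T,\xi\cdot Y]\,e^{i(1-t)\xi\cdot Y}dt .
\]
Iterating it with $T=|D|$ gives $\|\delta^k(u)\|\lesssim(1+|\xi|/r)^k$. Hence $u$ preserves tempered vectors for $|\xi|\le1/r$, and larger $\xi$ contribute $O(r^\infty)$ to all our integrals. By \eqref{eq:comm}, for $|\xi|\le1/r$ we have $\Gamma_au\equiv u\Gamma_a$, $Zu\equiv u(Z+\xi\cdot\Gamma)$ and $\partial u/\partial\xi_a\equiv iY_au$. Therefore, uniformly for $x\in\Omega$,
\begin{gather*}
Y_af(Y)\equiv(y_af)(Y),\qquad \Gamma_af(Y)\equiv f(Y)\Gamma_a,\\
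Zf(Y)\equiv f(Y)Z-i\sum_b(\partial_bf)(Y)\Gamma_b .
\end{gather*}
Put $\Psi(x)=g(Y^x)\psi$, and let $\|\cdot\|_*$ be the norm of $L^2(\Omega,r^{-m}dx;H)$. By these rules, $L_x^k\Psi(x)$ is, up to $O(r^\infty)$, a finite sum of terms $f(Y^x)w\psi$, with $w$ a word in $Z$ and the $\Gamma_a$. Since $\partial_bg=-y_bg$, the rules also give $(GY+iP)_a\,g(Y)\equiv i\,g(Y)P_a$. By \eqref{eq:plancherel},
\begin{equation}\label{eq:Psi}
\|L_x^k\Psi\|_*\lesssim1\quad(k\ge0),\qquad \|(GY^x+iP)_a\Psi\|_*\lesssim r .
\end{equation}

{\em Step 2: the pieces are almost ground states.} By the first bound and (D), there is a $\Lambda\lesssim1$ such that replacing $\Psi(x)$ by $\one_{[0,\Lambda]}(L_x)\Psi(x)$ changes $\Psi$ and $L_x\Psi$ by $O(r^\infty)$ in $\|\cdot\|_*$. We make this replacement. It preserves \eqref{eq:Psi}, because $\|(GY+iP)_a\phi\|\lesssim\|(1+L)\phi\|$ for all $\phi$. By Proposition \ref{prop:manifold}, $\Psi$ is now supported at distance $\lesssim r$ from $M$.

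Let $\bar x\in M$ be the point nearest to $x$. The vector $\Psi(x)/\|\Psi(x)\|$ is localized at $x$, hence at $\bar x$. Since $x-\bar x$ is normal to $M$, we have $GY^x=Y^{\bar x}+\cO(r)$. So $(GY^x+iP)_a=A^{\bar x}_a+\cO(r)$, and Proposition \ref{prop:osc} gives
\[
\|(1-\Pi_{\bar x})\Psi(x)\|^2\lesssim\sum_a\|(GY^x+iP)_a\Psi(x)\|^2+r\|\Psi(x)\|^2 .
\]
Thus $\|(1-\Pi_{\bar x})\Psi\|_*\lesssim r^{1/2}$. By (U) and (D) there is also a $\Lambda'\lesssim1$, $\Lambda'\ge d+1$, such that the local family $Q_y=\one_{[0,\Lambda']}(L_y)$ satisfies $\|(1-Q_{\bar x})\Psi\|_*=O(r^\infty)$.

{\em Step 3: integration along the normals.} By \eqref{eq:plancherel},
\[
\psi=(2\pi)^{-m/2}r^{-m}\int\Psi(x)\,dx+O(r^\infty).
\]
Use tubular coordinates, whose Jacobian lies between $\frac12$ and $2$, and integrate first along the normal discs. This gives $\psi=\kappa\int_M\phi(y)\,dy+O(r^\infty)$ for a function $\phi\in L^2(M;H)$. The discs have volume $\lesssim r^{m-d}$, so the Cauchy--Schwarz inequality gives
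\[
\|\phi\|\lesssim1,\qquad \|(1-\Pi)\phi\|\lesssim r^{1/2},\qquad \|(1-Q)\phi\|=O(r^\infty).
\]
Hence $\psi=U\Pi\phi+U_Q(1-\Pi)\phi+O(r^\infty)$, and Lemma \ref{lma:kernel}$(i)$ proves \eqref{eq:onto}.

To finish, let $\|\psi\|_1\le1$ and put $\psi'=\psi-UU^*\psi$. By Lemma \ref{lma:intertwine} we have $\|\nabla U^*\psi\|\lesssim1$ and $\|\psi'\|_1\lesssim1$. By Lemma \ref{lma:kernel}$(iii)$, $U^*\psi'=(1-U^*U)U^*\psi=O(r)$. Applying \eqref{eq:onto} to $\psi'$ gives
\[
\|\psi'\|^2=\langle U^*\psi',\sigma\rangle+O(r^{1/2})\|\psi'\|\lesssim r+r^{1/2}\|\psi'\|,
\]
so $\|\psi'\|\lesssim r^{1/2}$.
\endproof

\subsection{The potential, and the end of the proof}
Call $\psi\in H$ {\em tame} if $\|\psi\|_1\lesssim1$, and a smooth section $\sigma$ {\em tame} if $\|\sigma\|+\|\nabla\sigma\|\lesssim1$. The operators $U$, $U^*$, $\Gamma_a$ and $c_a$ preserve tameness. Write $\approx$ for equality up to $O(r^{1/2})$.

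Let $T$ be as in Lemma \ref{lma:intertwine}$(iii)$, let $W$ be given by Lemma \ref{lma:kernel}$(ii)$, and put $V=W^*$. For tame $\psi$, Proposition \ref{prop:complete} gives $U_T^*\psi\approx U_T^*UU^*\psi\approx WU^*\psi$. So for every smooth $\sigma$ with $\|\sigma\|\lesssim1$,
\begin{equation}\label{eq:key1}
\langle\psi,DU\sigma\rangle\approx\langle U^*\psi,(D_0+V)\sigma\rangle .
\end{equation}
Taking $\psi=U\sigma'$, we get for tame $\sigma,\sigma'$
\begin{equation}\label{eq:key2}
\langle U\sigma',DU\sigma\rangle\approx\langle\sigma',(D_0+V)\sigma\rangle .
\end{equation}

Call a smooth endomorphism $V'=O(1)$ of $S$ {\em invisible} if $\langle\sigma',V'\sigma\rangle\approx0$ for all tame $\sigma,\sigma'$. Invisible endomorphisms form a linear space. It is stable under adjoints, under multiplication by the $c_a$ on either side, and under conjugation by a grading or real structure.

By \eqref{eq:key2}, $V-V^*$ is invisible. If $u$ is a grading or real structure with $uD=\pm Du$, then $V\mp uVu^{-1}$ is invisible, by \eqref{eq:key2} and Proposition \ref{prop:bundle}. Averaging over the finite group generated by these operations, we find a self-adjoint $V_0$ which has the required symmetries and for which $V-V_0$ is invisible.

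Suppose now that the geometry is pure. For tame $\sigma,\sigma'$, equation \eqref{eq:key2} and Lemma \ref{lma:intertwine}$(i)$ give
\[
\langle c_a\sigma',(D_0+V_0)c_a\sigma\rangle\approx\langle Uc_a\sigma',DUc_a\sigma\rangle\approx\langle U\sigma',\Gamma_aD\Gamma_aU\sigma\rangle .
\]
Sum over $a$, and use (A3) with $\Phi=0$, together with \eqref{eq:key2} and $\Theta(D_0)=0$. We find that $\Theta(V_0)$ is invisible. By Lemma \ref{lma:theta}$(ii)$, the spectral projection onto $\ker\Theta$ has the form $1-F(\Theta)\Theta$ for a polynomial $F$ depending only on $d$. It commutes with the adjoint and with the symmetries. So we may replace $V_0$ by its projection, which changes it by an invisible term. Then $D_0+V_0$ is the Dirac operator of a Clifford connection.

In all cases put $D_M=D_0+V_0$. Part $(iii)$ of the theorem holds by construction.

Let $\sigma$ be smooth with $\|\sigma\|+\|D_M\sigma\|\lesssim1$. By \eqref{eq:garding}, $\|\nabla\sigma\|\lesssim r^{-1/2}$, so Lemma \ref{lma:kernel}$(iii)$ gives $\sigma\approx U^*U\sigma$. By Lemma \ref{lma:intertwine}, $U\sigma$ is tame, and hence so is $U^*U\sigma$. For tame $\psi$, equation \eqref{eq:key1} now gives
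\[
\langle\psi,(DU-UD_M)\sigma\rangle\approx\langle U^*\psi,(V-V_0)U^*U\sigma\rangle\approx0 .
\]
Combine this with Lemmas \ref{lma:kernel} and \ref{lma:intertwine}, Proposition \ref{prop:complete}, the principle (U) and the density of smooth sections. We obtain the bound on $\|U\|$ and \eqref{eq:main1}--\eqref{eq:main3}, with a constant $\lesssim r^{1/2}$ in place of $\eta$. For large $N$ this constant is at most $r^{1/3}$, and the reach of $M$ is at least $1/(NK)$. This contradicts the choice of the counterexamples and proves Theorem \ref{thm:main}. \qed

\section{Spectrum, spin structure and topology}\label{sect:conseq}
We keep the notation of Theorem \ref{thm:main}, and take $N$ large enough in terms of $m$. Note that $\eta\le K^{-N/3}$ is then much smaller than the reach of $M$.

\subsection{The spectrum}
The low eigenvalues of $D$, with their multiplicities, are those of a Dirac operator up to a small error.

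\begin{corl}\label{corl:spec}
Let $I\subset[-\eta^{-1/5},\eta^{-1/5}]$ be an interval and let $I'$ be its $\eta^{1/2}$-neighbourhood. Counting multiplicities, $D_M$ has at least as many eigenvalues in $I'$ as $D$ has in $I$. The same holds with $D$ and $D_M$ exchanged.
\end{corl}
\proof
By \eqref{eq:main3}, $\|(D_M+i)^{-1}U^*-U^*(D+i)^{-1}\|\le2\eta$. The images of $I$ and $\R\setminus I'$ under $\lambda\mapsto(\lambda+i)^{-1}$ are at distance at least $\eta^{9/10}/6$. If two normal operators $B,B'$ have spectra at distance $s$, then $\|T\|\le C\|BT-TB'\|/s$ for all $T$, with a universal constant \cite{BDM}. Hence
\[
\|(1-\one_{I'}(D_M))\,U^*\,\one_I(D)\|\le C\eta^{1/10}.
\]
By \eqref{eq:main1}, $\|U^*\psi\|\ge\frac12\|\psi\|$ on the range of $\one_I(D)$. So $\one_{I'}(D_M)U^*$ is injective there. The other direction is symmetric.
\endproof

\subsection{Spin manifolds}
The rank of $S$ is read off from the matrices: it is the number of eigenvalues of $L_x$ in $[0,d+1]$.

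\begin{corl}\label{corl:spin}
Suppose that the $\eps$-geometry is pure, has a real structure, and has a grading if $d$ is even. Suppose that $S$ has rank $2^{\lfloor d/2\rfloor}$. Then $M$ is a spin manifold, $S$ is the spinor bundle of a spin structure, and $D_M$ is the Dirac operator of the Levi-Civita connection.
\end{corl}
\proof
The fibres of $S$ are irreducible Clifford modules. The suitably normalized Clifford volume element equals $\pm1$ for odd $d$, and $\pm\gamma$ for even $d$. This orients $M$, and $S$ defines a spin$^c$ structure. If $JD=\epsilon' DJ$, then $Jc(v)=-\epsilon' c(v)J$. Such an antiunitary reduces the structure to a spin structure \cite{Ply86}, whose spin connection commutes with $J$. Let $D_{\mathrm{spin}}$ be its Dirac operator, so that $JD_{\mathrm{spin}}=\epsilon'D_{\mathrm{spin}}J$. By irreducibility, any Clifford connection differs from the spin connection by $iB$ for a real one-form $B$. Thus $D_M=D_{\mathrm{spin}}+c(B)$, and $JD_M=\epsilon'D_MJ$ forces $B=0$.
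\endproof

\subsection{The diffeomorphism type}

\begin{corl}\label{corl:top}
$(i)$~For fixed $m$ and $K$, the manifolds $M$ fall into finitely many diffeomorphism types, whatever the dimension of $H$.\newline
$(ii)$~For fixed $H$, $d$, $K$, $\eps$ and $r$, the diffeomorphism type of $M$ depends only on the matrices $(X,D)$, and is a locally constant function of them.\newline
$(iii)$~For the truncations of $M_0$ in Proposition \ref{prop:trunc}, with $r=\eps^{1/N}$ and $\Lambda$ large, $M$ is diffeomorphic to $M_0$ by a map with bi-Lipschitz constant $1+O(\Lambda^{-1/6N})$.
\end{corl}
\proof
$(i)$~These manifolds lie in a fixed ball and have reach at least $1/(NK)$. The closed subsets of a ball are totally bounded for the Hausdorff distance, so Lemma \ref{lma:close} applies.\newline
$(ii)$~Let $M$ and $M'$ be obtained from equal or sufficiently close matrices. For $x\in M$ the matrix $L_x$ has an eigenvalue at most $d+\eta$. So $L'_x$ has one at most $d+1\le\log(1/r)$, and $x$ is within $\eta$ of $M'$. By symmetry the Hausdorff distance is at most $\eta$, and Lemma \ref{lma:close} applies.\newline
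$(iii)$~Here constants may depend on $M_0$ and $\mathcal D$. Let $y_a$ be the coordinate functions on $M_0$. If $x\in M$ and $\psi\in S_x$ is a unit vector, then $\|\psi\|_1\le C/r$ and $\|(X_a-x_a)\psi\|\le Cr$. Hence
\[
\|(y_a-x_a)\psi\|\le Cr+C/(\Lambda r)\le Cr,
\]
so $\dist(x,M_0)\le Cr$. Conversely, let $x\in M_0$. Take a unit section $\phi$ supported in $B(x,r)$ with $\|\phi\|_1\le C/r$. Then $\|\phi-P_\Lambda\phi\|\le Cr^2$ and $\langle L_x\rangle_{P_\Lambda\phi}\le C$. For large $\Lambda$, Theorem \ref{thm:main}$(i)$ gives $\dist(x,M)\le\eta$. Apply Lemma \ref{lma:close} once more.
\endproof

By Nash's theorem, one value of $m$, and hence of $N$, serves for all closed Riemannian manifolds of dimension $d$. Every closed spin $d$-manifold is therefore reconstructed, for a suitable $K$, from pure $\eps$-geometries with arbitrarily small $\eps$.

\section{Outlook}\label{sect:outlook}
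The conditions of Definition \ref{defn:axioms} single out a set of finite matrices on which a sum over geometries can be formulated. Each of its points carries a manifold, the topology is constant on each component, and all closed spin manifolds occur as the parameters vary. Corollary \ref{corl:spec} compares the spectral action of the matrices with that of $D_M$ below the energy $\eta^{-1/5}$. Extracting the Einstein--Hilbert term from this comparison needs uniform bounds on the higher derivatives of the metric and the connection, which we have not proved.

Three further questions remain. The first is to find the best exponent in Theorem \ref{thm:main}. The second is to replace the isometric coordinates by the sphere-valued coordinates and the higher Heisenberg relation of \cite{CCM15}. The third is to allow the $X_a$ to commute only up to a deformation parameter, so that the reconstructed space is itself noncommutative.

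\end{document}
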